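# Maslov data are necessary for spectral Fukaya categories

Claude

*Autonomous unpublished manuscript*

**Abstract.** Maslov data over a ring spectrum $R$ are expected to suffice for defining Fukaya categories over $R$. We prove that no weaker tangential condition can suffice. Every stable tangential type with $2c_1=0$ and nonzero Maslov obstruction is realised by a Weinstein manifold whose compact and wrapped Fukaya categories have no lift to $R$, even abstractly and up to Morita equivalence. Here $R$ is connective and satisfies mild finiteness conditions. It follows that a ring to which all graded Fukaya categories lift must be complex orientable. We also show that the integral wrapped Fukaya categories of complements of smooth anticanonical divisors in projective space detect their odd-primary Maslov obstructions, answering a question of Álvarez-Gavela, Large and Ward.

## 1. Introduction

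Throughout, $R$ is a connective $E_\infty$-ring such that $\Lambda=\pi_0R$ is a principal ideal domain, and $R_j=\tau_{\le j}R$. Bott periodicity and the $J$-homomorphism give an infinite loop map
$$m_R:BU\simeq B^2(\mathbb Z\times BU)\longrightarrow B^2\mathrm{Pic}(R).$$
A complex bundle $E$ on a space $K$ therefore has a *Maslov obstruction* $m_R(E)\in[K,B^2\mathrm{Pic}(R)]$. It refines $2c_1(E)$ and vanishes on complexified real bundles. The fibre of $B^2\mathrm{Pic}(R)\to B^2\mathrm{Pic}(R_j)$ is $(j+3)$-connected, so
$$\dim K\le j+3\ \text{ and }\ m_{R_j}(E)=0\quad\Longrightarrow\quad m_R(E)=0. \tag{1}$$
*Maslov data* over $R$ on a symplectic manifold $X$ are a nullhomotopy of $m_R(TX)$.

Let $X$ be a Weinstein manifold with $2c_1(X)=0$. A grading and a background class in $H^2(X;\mathbb Z/2)$ determine the wrapped Fukaya category $\mathcal W(X;\Lambda)$ and its full subcategory $\mathcal F(X;\Lambda)$ of closed exact branes. A central problem of Floer homotopy theory is to decide when these categories come from $R$. We use a very weak notion of lift. Let $\mathrm{Cat}_R$ denote the small idempotent complete stable $R$-linear $\infty$-categories.

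**Definition.** An *$R$-lift* of a $\Lambda$-linear $A_\infty$-category $\mathcal D$ is a category $\tilde{\mathcal D}\in\mathrm{Cat}_R$ with a $\Lambda$-linear equivalence $\tilde{\mathcal D}\otimes_R\Lambda\simeq\mathrm{Perf}\,\mathcal D$.

The lift need not have a geometric origin, and no particular object is required to lift.

### Previous results

Spectral Floer theory has been constructed under tangential hypotheses such as a stable polarisation; see for example [Lar, PS]. Nadler and Shende [NS] construct microsheaf categories over $R$ from Maslov data, and the Floer-theoretic counterpart has been announced in [ABDP].

Much less was known in the opposite direction.

- Álvarez-Gavela, Large and Ward [AGLW] showed that many complements of smooth anticanonical divisors in $\mathbb P^n$ have no Maslov data over the sphere spectrum $\mathbb S$. Their Question 1.7 asks whether the integral Fukaya categories of these manifolds detect this.
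- Blakey and Porcelli [BP] showed that the canonical $MU$-valued symplectic cohomology need not be induced from $\mathbb S$. Their examples are cotangent bundles of spin manifolds, whose integral theories do lift.
- Ward [War] gave the first Weinstein manifold without a spherical Fukaya category. It is an eight-manifold homotopy equivalent to $S^4$, in which the endomorphism algebra of a generating Lagrangian has no spherical refinement. The obstruction is $2$-primary: it is the absence of a unital multiplication on the mod $2$ Moore spectrum.

### New results

Call $R$ *admissible* if the torsion subgroups of $\Lambda^\times$ and of each $\pi_iR$, $i\ge1$, have finite exponent. Examples include $\mathbb S$, $ko$, $tmf$, $MSpin$, $MSU$ and $MU$, their localisations at sets of primes, and their $p$-completions.

**Theorem A.** *Let $R$ be admissible. Let $E$ be a complex vector bundle on a finite connected complex $K$, with $2c_1(E)=0$ and $m_R(E)\neq0$. For every $r$ there are a Weinstein manifold $X$ and an $r$-connected map $f:X\to K$ such that:*

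1. *$TX$ is stably isomorphic to $f^*E$;*
2. *for every grading and background class, neither $\mathcal W(X;\Lambda)$ nor $\mathcal F(X;\Lambda)$ has an $R$-lift.*

Thus ordinary Fukaya categories detect the whole Maslov obstruction, including its higher-order and odd-primary parts.

Every manifold with $c_1=0$ has Maslov data over $MU$. The next result says that $MU$ is the optimal universal coefficient ring.

**Corollary B.** *Let $R$ be admissible. Suppose that $\mathcal W(X;\Lambda)$ has an $R$-lift for every $3$-connected Weinstein manifold $X$, or that the same holds for $\mathcal F(X;\Lambda)$. Then $R$ is complex orientable, and there is an $E_2$-ring map $MU\to R_j$ for every $j$.*

This rules out $ko$, $tmf$, $MSpin$, $MSU$, and $\mathbb S[1/d]$ for every $d$.

**Corollary C.** *For every prime $p$ and every $r$ there is an $r$-connected Weinstein manifold $X$ such that $\mathcal W(X;\mathbb Z_p)$ has no lift to the $p$-complete sphere.*

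The method also applies to the manifolds of [AGLW]. Here admissibility is not needed.

**Theorem D.** *Let $X$ be the complement of a smooth anticanonical divisor in $\mathbb P^n$, $n\ge4$. If $\mathcal W(X;\Lambda)$ has an $R$-lift for some background class, then $m_R(TX)$ vanishes on the $(n-1)$-skeleton of $X$.*

*In particular, suppose $n+1=pq$, where $p$ is an odd prime, $q\ge3$ and $p\nmid q$. Then $\mathcal W(X;\mathbb Z)$ has no $\mathbb S$-lift for any background class.*

These are exactly the manifolds in [AGLW, Question 1.7], so the answer to that question is yes. The condition holds for $n=11$ and for a set of $n$ of density one.

We prove necessity only; we do not construct spectral Fukaya categories. Maslov data cannot be necessary for every individual manifold, since subcritical manifolds have zero wrapped category. This is why Theorem A is a statement about tangential types.

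### The idea

By a theorem of Lurie, Maslov data on a flat monomial bundle amount to a family of $R$-linear categories whose fibre is a tensor power of the type $A$ quiver category. We find such a family mapping to the Fukaya category by functors that have no deformations or obstructions in a long range of degrees. Any lift of the Fukaya category then lifts the whole family, and so produces Maslov data.

Obstruction theory along the Postnikov tower is used to construct lifts in [Rez, §9], following Petrov and Vologodsky. The use of subcritical handles to change the topology is taken from [War].

## 2. Rigid objects and thin diagrams

Complexes are graded cohomologically, and all operations are derived. For a complex $Z$ of $\Lambda$-modules, write $Z\ge\ell$ if $Z$ is equivalent to a bounded complex of finite free modules in degrees $\ge\ell$. This property is preserved by extensions and by limits over finite posets, and the bounds add under tensor product.

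Let $\mathcal E\in\mathrm{Cat}_\Lambda$. An object $M$ is *proper* if $\hom(T,M)$ is perfect for all $T\in\mathcal E$. It is *$\ell$-rigid* if it is proper and $\mathrm{cofib}(\Lambda\to\mathrm{End}\,M)\ge\ell$.

**Lemma 2.1.** *Let $\tilde{\mathcal E}\in\mathrm{Cat}_{R_j}$ and $\mathcal E=\tilde{\mathcal E}\otimes_{R_j}\Lambda$. Every $(j+3)$-rigid object $M\in\mathcal E$ lifts to an object $\tilde M\in\tilde{\mathcal E}$, unique up to isomorphism. Moreover $R_j\to\tau_{\ge0}\mathrm{End}(\tilde M)$ is an equivalence.*

*Proof.* For every $\Lambda$-module $I$, rigidity gives
$$\mathrm{Ext}^q(M,M\otimes I)=0\qquad(1\le q\le j+2). \tag{2}$$
The Postnikov tower of $R_j$ gives each $T\in\mathrm{Ind}\,\tilde{\mathcal E}$ a finite functorial filtration with graded pieces $T_\Lambda\otimes_\Lambda\pi_iR[i]$, $0\le i\le j$. In particular, reduction to $\Lambda$ is conservative.

*Existence.* For a commutative $R_j$-algebra $R'$, let $\mathcal M(R')$ be the category of $R_j$-linear exact functors $\tilde{\mathcal E}^{op}\to\mathrm{Perf}(R')$. It is a full subcategory of $\mathrm{Ind}\,\tilde{\mathcal E}\otimes R'$, and $M\in\mathcal M(\Lambda)$ by properness.

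Fix $1\le i\le j$, and put $I=\pi_iR$ and $\Lambda'=\Lambda\oplus I[i+1]$. Postnikov stages are square-zero extensions [HA, §7.4.1], so $R_i\simeq R_{i-1}\times_{\Lambda'}\Lambda$. Perfect modules satisfy patching for this square [SAG, §16.2]. Hence
$$\mathcal M(R_i)\simeq\mathcal M(R_{i-1})\times_{\mathcal M(\Lambda')}\mathcal M(\Lambda).$$
Suppose $M_{i-1}\in\mathcal M(R_{i-1})$ lifts $M$, and let $M'$ be its base change to $\Lambda'$. Over $\Lambda$, the object $M'$ is an extension of $M$ by $M\otimes I[i+1]$. It splits by (2) with $q=i+2$. A splitting induces a map $M\otimes\Lambda'\to M'$, which is an equivalence because it reduces to the identity. Patching gives a lift in $\mathcal M(R_i)$.

By induction we obtain $\tilde M\in\mathrm{Ind}\,\tilde{\mathcal E}$. The functor $T\mapsto\hom(\tilde M,T)$ has a finite filtration with pieces $\hom(M,T_\Lambda\otimes\pi_iR[i])$. These preserve sums, so $\tilde M$ is compact and lies in $\tilde{\mathcal E}$.

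*Uniqueness.* Given a second lift $\tilde M'$, lift $\mathrm{id}_M$ successively to maps $\tilde M\to\tilde M'\otimes R_i$. The obstructions vanish by (2) with $q=i+1$. The resulting map is an equivalence by conservativity.

*Endomorphisms.* The cofibre $Z$ of $R_j\to\mathrm{End}(\tilde M)$ has a finite filtration with pieces $Z_\Lambda\otimes\pi_iR[i]$, where $Z_\Lambda\ge j+3$. So its homotopy groups lie in degrees $\le-3$. ∎

Let $Q$ be a finite poset with contractible nerve, and let $\ell\ge1$. A diagram $D:Q\to\mathcal E$ of proper objects is *$\ell$-thin* if for all $x\le y$ the structure map satisfies
$$\mathrm{cofib}\big(\Lambda\to\hom(Dx,Dy)\big)\ge\ell .$$
External tensor products of $\ell$-thin diagrams are $\ell$-thin.

**Lemma 2.2.** *(a) An $\ell$-thin diagram is an $\ell$-rigid object of $\mathrm{Fun}(Q,\mathcal E)$.*

*(b) If $D,D'$ are $\ell$-thin and each $D'x$ is isomorphic to a shift of $Dx$, then $D'$ is isomorphic to a shift of $D$.*

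*Proof.* We have $\hom(D,D')=\lim_{x\le y}\hom(Dx,D'y)$. The limit is over the twisted arrow poset of $Q$, which is finite and contractible. The limit of the constant diagram $\Lambda$ is therefore $\Lambda$, and (a) follows.

For (b), write $D'x\cong Dx[s_x]$. For $x\le y$, both $\hom(Dx,Dy)$ and $\hom(D'x,D'y)$ have lowest cohomology in degree zero, so $s_x=s_y$. After a shift, assume all $s_x=0$ and choose isomorphisms $u_x:Dx\to D'x$.

The space $\mathrm{Map}(Dx,D'y)$ is then a discrete free module of rank one. It is generated by $u_y\circ D(x\le y)$, and also by $D'(x\le y)\circ u_x$. So all transition maps in the limit are bijective. By contractibility, a generator of the limit restricts to a generator of each $\mathrm{Map}(Dx,D'x)$. It is an isomorphism $D\to D'$. ∎

We will apply Lemma 2.1 to diagrams, using $\mathrm{Fun}(Q,\tilde{\mathcal E})\otimes\Lambda\simeq\mathrm{Fun}(Q,\mathcal E)$.

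## 3. Maslov data as families of categories

Fix $k\ge3$. Let $\mathcal C\in\mathrm{Cat}_{\mathbb S}$ be freely generated by a chain $P_1\to\dots\to P_{k-1}$. Put $P_0=0$ and $C_{ab}=\mathrm{cofib}(P_a\to P_b)$ for $0\le a<b<k$. Extend this to all $a<b<a+k$ by the rule
$$C_{b,a+k}=C_{ab}[1].$$
The rotation $\tau$ of $\mathcal C$ satisfies $\tau C_{ab}\cong C_{a+1,b+1}$ and $\tau^k\cong[2]$.

We use the following form of Lurie's rotation invariance theorem. See [Rot, §§3.5, 4.3–4.6] for the equivariance and [Rot, §§5–6] for the identification of the action.

**Theorem 3.1 (Lurie).** *The categories $\mathcal C$, for varying $k$, form a functor from the paracyclic category to $\mathrm{Cat}_{\mathbb S}$, under which a generator of the automorphism group $\frac1k\mathbb Z$ acts by $\tau$. This functor is $B\mathbb Z$-equivariant. The action of $B\mathbb Z$ on $\mathrm{Cat}_{\mathbb S}$ is induced, up to sign, by the $E_2$-map*
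$$\mathbb Z\simeq\Omega^2BU(1)\to\Omega^2BU\simeq\mathbb Z\times BU\xrightarrow{J}\mathrm{Pic}(\mathbb S).$$

The component of the unit in the commutative monoid $\mathrm{Cat}_R^\simeq$ is $B\mathrm{Pic}(R)$. Let $\mathcal Q_R$ be the homotopy quotient of $\mathrm{Cat}_R^\simeq$ by this group. It is a commutative monoid, and there is a fibre sequence of $E_\infty$-maps
$$\mathrm{Cat}_R^\simeq\longrightarrow\mathcal Q_R\xrightarrow{\ \partial\ }B^2\mathrm{Pic}(R).$$
Restrict Theorem 3.1 to $B(\frac1k\mathbb Z)$, take $B\mathbb Z$-orbits, and extend scalars to $R$. This gives a map $\kappa_1:B\mu_k\to\mathcal Q_R$ with $\partial\kappa_1=\pm m_R(\chi)$, where $\chi$ is the standard character of $\mu_k$.

Now fix $N\ge1$ and put
$$\mathcal A=\mathcal C^{\otimes N},\qquad J=\{1<\dots<k-1\}^N,\qquad\Gamma=\mu_k\wr\Sigma_N\subset U(N).$$
The category $\mathcal A$ is freely generated by the $J$-diagram $P_\alpha=P_{\alpha_1}\boxtimes\dots\boxtimes P_{\alpha_N}$. So functors out of $\mathcal A$ are $J$-diagrams. Let $\rho$ be the standard representation of $\Gamma$, and let $\sigma$ be the permutation representation of its quotient $\Sigma_N$.

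Extend $\kappa_1$ to the free commutative monoid on $B\mu_k$. In weight $N$ this gives $\kappa:B\Gamma\to\mathcal Q_R$, sending the base point to $\mathcal A_R$. Both $\partial$ and $m_R$ are $E_\infty$-maps, and $\sigma$ is a complexification. Hence
$$\partial\kappa=\pm m_R(\rho-\sigma)=\pm m_R(\rho).$$

Define $\mathfrak B_R=B\Gamma\times_{\mathcal Q_R}\mathrm{Cat}_R^\simeq$. It is the fibre of $\partial\kappa$, so
$$h:K\to B\Gamma\text{ lifts to }\mathfrak B_R\iff m_R(h^*\rho)=0. \tag{3}$$
The space $\mathfrak B_R$ carries a family of $R$-linear categories $\mathcal A_b$, with fibre $\mathcal A_R$ at the base point $b_0$. The fibration $B\mathrm{Pic}(R)\to\mathfrak B_R\to B\Gamma$ shows two things.

- The group $\hat\Gamma=\pi_1\mathfrak B_R$ is an extension of $\Gamma$ by $\pi_0\mathrm{Pic}(R)=\mathbb Z$, and is independent of $R$. The subgroup $\mathbb Z$ acts on $\mathcal A_R$ by shifts. Up to shift, an element of $\hat\Gamma$ acts by the rotations and the permutation of factors prescribed by its image in $\Gamma$.
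- The identity component of $\Omega\mathfrak B_R$ is $BGL_1(R)$, acting by scalars.

For $\tilde{\mathcal E}\in\mathrm{Cat}_{R_j}$, let $\mathfrak M(\tilde{\mathcal E})$ be the space of pairs $(b,G)$, where $b\in\mathfrak B_{R_j}$ and $G:\mathcal A_b\to\tilde{\mathcal E}$ is an $R_j$-linear functor. It is functorial in $\tilde{\mathcal E}$ as a space over $\mathfrak B_{R_j}$.

Suppose $F:\mathcal A_\Lambda\to\mathcal E$ is $(j+3)$-rigid as a $J$-diagram. By Lemma 2.1 it has a lift $\tilde F$, unique up to isomorphism. Let $\mathfrak N(F)\subset\mathfrak M(\tilde{\mathcal E})$ be the component of $(b_0,\tilde F)$.

**Proposition 3.2.** *(a) If $F'\cong Fg$ with $g\in\hat\Gamma$, then there is a path from $(b_0,\tilde F')$ to $(b_0,\tilde F)$ lying over $g$.*

*(b) The space $\mathfrak N(F)$ is aspherical. Its fundamental group maps isomorphically onto*
$$\mathrm{Stab}(F)=\{g\in\hat\Gamma: Fg\cong F\}.$$

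*Proof.* Precomposition with $g$ preserves rigidity. Both $\tilde F'$ and $\tilde Fg$ lift $F'$, so they are isomorphic. This proves (a).

The loop space of $\mathfrak N(F)$ is the fibre over $\tilde F$ of the orbit map
$$\Omega\mathfrak B_{R_j}\longrightarrow\mathrm{Fun}_{R_j}(\mathcal A_{R_j},\tilde{\mathcal E})^\simeq .$$
On the component of $g$, this is the scalar map $BGL_1(R_j)\to B\mathrm{Aut}(\tilde Fg)$. It is an equivalence by the last assertion of Lemma 2.1. So the fibre is the discrete set of $g$ with $\tilde Fg\cong\tilde F$. By uniqueness of lifts, this set is $\mathrm{Stab}(F)$. ∎

## 4. Reduction to finite monomial groups

**Proposition 4.1.** *Let $R,K,E$ be as in Theorem A, with $E$ of rank $N$. For some $k\ge3$ there are a finite connected complex $K'$ and maps $q:K'\to K$ and $h:K'\to B\Gamma$ such that $q^*E\cong h^*\rho$ and $m_R(h^*\rho)\ne0$.*

*Proof.* Let $G$ be the connective spectrum with $\Omega^\infty G=B^2\mathrm{Pic}(R)$, and put $x=m_R(E)\in G^0(K)$. Since $2c_1(E)=0$, the class $x$ comes from the finite group $[K,B^3GL_1(\mathbb S)]$. So $x$ is torsion.

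A nonzero multiple of the identity of $\Sigma^\infty_+K$ factors through a finite wedge of spheres. By admissibility, the torsion subgroup of $G^0(K)$ therefore has a finite exponent $\nu$. It follows that $x\notin\nu G^0(K)$: if $x=\nu y$, then $y$ is torsion and $x=0$. Equivalently, $x$ restricts nontrivially to $Y\wedge K_+$, where $Y$ is the fibre of $\nu:\mathbb S\to\mathbb S$.

Let $\mathrm{Fr}\to K$ be the unitary frame bundle of $E$. Let $H=U(1)\wr\Sigma_N$ be the normaliser of the maximal torus $T$. The manifold $U(N)/H$ has Euler characteristic one. By the Becker–Gottlieb transfer [BG], the map $\Sigma^\infty_+\mathrm{Fr}/H\to\Sigma^\infty_+K$ has a section.

Write $\Gamma_k=\mu_k\wr\Sigma_N$ and let $k$ run through $3!,4!,\dots$. The fibre of $\mathrm{hocolim}_k\,\mathrm{Fr}/\Gamma_k\to\mathrm{Fr}/H$ is $\mathrm{hocolim}_k\,T/\mu_k^N=K(\mathbb Q^N,1)$. So this map is a mod $\nu$ homology equivalence, and it becomes an equivalence after smashing with $Y$.

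The spectrum $Y\wedge K_+$ is finite, so the section factors through a finite stage. Thus $Y\wedge(\mathrm{Fr}/\Gamma_k)_+\to Y\wedge K_+$ has a section for some $k$. Take $K'$ to be a finite model of $\mathrm{Fr}/\Gamma_k$. Then $q^*x\ne0$, and $q^*E$ is associated with $\rho$. ∎

## 5. Proof of Theorem A

Take $k,K',q,h$ from Proposition 4.1. After a homotopy equivalence, $K'$ is a union of faces of a cube $[0,1]^d$: use the cubical subdivision of a simplicial model [BuP, §2.9]. Let $\mathcal P$ be its face poset, and put $j=\dim K'$.

The reduced $K$-theory class of $h^*\sigma$ is torsion, because this bundle has finite structure group. Choose $n\ge\max(j+5,\,2r+3)$ so that $(n-1)h^*\sigma$ is stably trivial.

We use three standard facts about closed exact branes.

- **Locality.** The $A_\infty$-category of such branes in a Liouville subdomain is the same whether it is computed in the subdomain or in the ambient manifold [Sei, Lemma 7.5].
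- **Künneth.** Taking products defines a fully faithful functor $\mathcal F(X_1)\otimes\mathcal F(X_2)\to\mathcal F(X_1\times X_2)$ [GPS1, Theorem 1.5].
- **The exact triangle.** Over any field, the Dehn twist of $L$ about a sphere $S$ is isomorphic to the cone of $\hom(S,L)\otimes S\to L$ [Sei, Theorem 17.16].

### Step 1: the fibre

Let
$$V=\{x^k+y_1^2+\dots+y_n^2=1\}\subset\mathbb C^{n+1},$$
with $\mu_k$ acting on $x$. It has an invariant Weinstein structure: perturb the squared norm to an invariant Morse function, and apply Moser's argument equivariantly.

Let $\zeta=e^{\pm2\pi i/k}$. For $a\ne b$ in $\mathbb Z/k$, let $S_{ab}$ be the Lagrangian matching sphere over the segment $[\zeta^a,\zeta^b]$ in the $x$-plane [KS, §6]. The group $\mu_k$ permutes these spheres. Spheres over disjoint segments are disjoint. Spheres over segments with one common endpoint meet transversely in one point.

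Dehn twists act on matching paths by half-twists. All triangles $(1,\zeta^a,\zeta^b)$ with $0<a<b<k$ have the same orientation. We can therefore choose the sign in $\zeta$ so that the twist of $S_{0b}$ about $S_{0a}$ is $S_{ab}$ for all such $a,b$.

**Lemma 5.1.** *There is a functor $\iota:\mathcal C_\Lambda\to\mathrm{Perf}\,\mathcal F(V;\Lambda)$ such that, for every $s$, the diagram $a\mapsto\iota\tau^sP_a$ is $(n-2)$-thin and $\iota\tau^sP_a$ is isomorphic to a shift of $S_{s,s+a}$.*

*Proof.* It suffices to work over $\mathbb Z$. For $0<a<b<k$, let $C$ be the cone of a generator of $HF(S_{0a},S_{0b})\cong\mathbb Z$. By the exact triangle, $C$ is a shift of $S_{ab}$ over every field. The perfect complex $\hom(C,S_{ab})$ thus has total rank two over every field, so its integral cohomology is free. Its lowest generator is an isomorphism over every field, and hence over $\mathbb Z$.

Grade the $S_{0a}$ so that each $HF(S_{0a},S_{0,a+1})$ lies in degree zero. Generators of these groups define $\iota$, with $\iota P_a=S_{0a}$. For $0<a<b<k-1$, the map
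$$\hom(S_{0a},S_{0b})\to\hom(S_{0a},S_{0,b+1})$$
is an equivalence, because $S_{0a}$ is disjoint from $S_{b,b+1}$. So every composite $\iota P_a\to\iota P_b$ is a generator. Hence $\iota C_{ab}$ is a shift of $S_{ab}$, which identifies the objects $\iota\tau^sP_a$.

The cofibre of $\hom(P_a,P_b)\to\hom(\iota P_a,\iota P_b)$ is zero for $a<b$. By Poincaré duality it is $\mathbb Z[-n]$ for $a\ge b$. Since $\tau^k\cong[2]$, we may assume $0\le s<k$. Each $\tau^sP_a$ is then an extension of objects $P_c[t]$ with $0\le t\le2$. So the cofibre of $\hom(\tau^sP_a,\tau^sP_b)\to\hom(\iota\tau^sP_a,\iota\tau^sP_b)$ is $\ge n-2$. For $a\le b$ the source is $\mathbb Z$, generated by the structure map. ∎

For $\alpha\in J$, put $S_\alpha=S_{0\alpha_1}\times\dots\times S_{0\alpha_N}\subset V^N$.

### Step 2: the base

Let $U$ be the plumbing of three copies of $T^*S^n$ in a chain, with zero sections $L_0,L_*,L_1$ and with $L_*$ in the middle. Give it a Weinstein structure whose skeleton is $L_0\cup L_*\cup L_1$ and in which each sphere is a union of stable manifolds. For this, use $0$-handles at the two intersection points, a $1$-handle joining them in $L_*$, and three $n$-handles. The bundle $TU$ is stably trivial.

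Grade the spheres so that $HF(L_0,L_*)$ and $HF(L_1,L_*)$ lie in degree zero. Generators give an $n$-thin diagram
$$L_0\longrightarrow L_*\longleftarrow L_1,$$
indexed by the face poset of $[0,1]$. Its $d$-th external power is an $n$-thin diagram $c\mapsto L_c\subset U^d$, indexed by the faces of $[0,1]^d$.

The compact set $\mathfrak s=\bigcup_{c\in\mathcal P}L_c$ is a union of stable manifolds for the product structure. So no Liouville trajectory runs from a critical point outside $\mathfrak s$ to one inside it. By rearrangement of critical values [Mil, Theorem 4.1], $\mathfrak s$ is the skeleton of a Weinstein subdomain $W\subset U^d$.

In the same way, for $e\in\mathcal P$ the set $\mathfrak s_e=\bigcup_{c\le e}L_c$ is the skeleton of a subdomain $W_e\subset W$. It is a product of $n$-spheres and chains of $n$-spheres, so $W_e$ is $2$-connected.

Choose a map $L_0\cup L_*\cup L_1\to[0,1]$ sending $L_0$ to $0$ and $L_1$ to $1$. Its $d$-th power gives a map $W\simeq\mathfrak s\to K'$ that sends $\mathfrak s_e$ into the closed cube $e$.

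### Step 3: the manifold

Pull back the $\Gamma$-cover of $K'$ classified by $h$ to a cover $\tilde W$ of the completion of $W$. Set
$$X_0=(\tilde W\times V^N)/\Gamma .$$
The action is free and preserves the product Weinstein structure. So $X_0$ is a Weinstein manifold. It has a map $f_0:X_0\to K'\to K$.

Equivariantly, $TV\oplus\mathbb C\cong\chi\oplus\mathbb C^n$. Hence $TX_0$ is stably the pullback of $\rho+(n-1)\sigma$. By the choice of $n$, this is stably $f_0^*E$.

Take a large Weinstein domain in $X_0$. By the usual procedure of surgery below the middle dimension, attach finitely many handles of index at most $r$ so that $f_0$ and the stable complex bundle isomorphism extend, and the extended map is $r$-connected. These handles are subcritical and almost complex, so they can be attached as Weinstein handles [CE, Theorem 13.1]. Completing gives $f:X\to K$ with property (1) of the theorem.

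Fix a grading and a background class on $X$. Let $\mathcal E$ be $\mathrm{Perf}\,\mathcal W(X;\Lambda)$ or $\mathrm{Perf}\,\mathcal F(X;\Lambda)$. In both categories, closed exact branes are proper objects.

### Step 4: local diagrams

Trivialise the $\Gamma$-cover over each closed cube $e\in\mathcal P$. This gives transition elements $\gamma_{ec}\in\Gamma$ for $c\le e$, forming a cocycle that represents $h$. It also gives embeddings $\psi_e:W_e\times V^N\to X_0$ satisfying
$$\psi_c=\psi_e\circ(\mathrm{id}\times\gamma_{ec})\quad\text{on }\mathfrak s_c\times V^N .$$

Since $W_e\times V^N$ is $2$-connected, the grading and background class of $X$ restrict to the standard ones. Locality and Künneth therefore give a diagram
$$\Phi_e:\mathcal P_{\le e}\times J\to\mathcal E,\qquad(c,\alpha)\mapsto\psi_e(L_c\times S_\alpha),$$
namely the external product of $c\mapsto L_c$ with $N$ copies of $\iota$. We also regard it as a functor $\mathcal A_\Lambda\to\mathrm{Fun}(\mathcal P_{\le e},\mathcal E)$.

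Let $g\in\hat\Gamma$ have image $\gamma\in\Gamma$. By Lemma 5.1, $\Phi_eg$ is $(n-2)$-thin, and its objects are shifts of $\psi_e(L_c\times\gamma S_\alpha)$. This has three consequences.

**(i) $\Phi_e$ is $(j+3)$-rigid.** This is Lemma 2.2(a), since $n-2\ge j+3$.

**(ii) For $c\le e$ there is $g_{ec}\in\hat\Gamma$ over $\gamma_{ec}$ with $\Phi_c\cong(\Phi_e|_{\mathcal P_{\le c}})\,g_{ec}$.** For any lift of $\gamma_{ec}$, corresponding objects of the two diagrams are represented by the same Lagrangians. These Lagrangians are $2$-connected, so their brane structures are unique up to shift. Apply Lemma 2.2(b), and absorb the resulting shift into the lift.

**(iii) $\mathrm{Stab}(\Phi_e)$ is trivial.** Suppose $\Phi_eg\cong\Phi_e$. By Künneth, $HF(\gamma S_\alpha,S_\alpha)$ has rank $2^N$ for every $\alpha$. Take $\alpha\in\{1,k-1\}^N$. Every factor of $S_\alpha$ and of $\gamma S_\alpha$ then lies over a side of the regular $k$-gon. Spheres over distinct sides meet in at most one point, so $\gamma S_\alpha=S_\alpha$. The case $\alpha=(1,\dots,1)$ shows that the rotations in $\gamma$ are trivial. The remaining cases show that the permutation is trivial. Thus $g$ is a shift. It is the zero shift because Floer cohomology of a closed brane is bounded and nonzero.

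### Step 5: a lift produces Maslov data

Suppose $\mathcal E$ has an $R$-lift, and let $\tilde{\mathcal E}$ be its base change to $R_j$. Restriction of diagrams gives a functor
$$e\longmapsto\mathfrak M\big(\mathrm{Fun}(\mathcal P_{\le e},\tilde{\mathcal E})\big)$$
from $\mathcal P^{op}$ to spaces over $\mathfrak B_{R_j}$.

By (i), each value has a distinguished component $\mathfrak N(\Phi_e)$. By (ii) and Proposition 3.2(a), these components form a subfunctor. By (iii) and Proposition 3.2(b), they are contractible. We obtain a map
$$K'\simeq|\mathcal P^{op}|\simeq\operatorname*{hocolim}_{e\in\mathcal P^{op}}\mathfrak N(\Phi_e)\longrightarrow\mathfrak B_{R_j}.$$

Each point $(b_0,\tilde\Phi_e)$ lies over the base point. For $c\le e$, the point $(b_0,\tilde\Phi_c)$ is joined to the restriction of $(b_0,\tilde\Phi_e)$ by a path over $g_{ec}$. So the composite $K'\to B\Gamma$ is classified by the cocycle $\gamma_{ec}$, and is homotopic to $h$.

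By (3), $m_{R_j}(h^*\rho)=0$. By (1), $m_R(h^*\rho)=0$. This contradicts Proposition 4.1 and proves Theorem A. ∎

## 6. Proofs of the corollaries

*Proof of Corollary B.* Theorem A with $r=4$ shows that $m_R(E)=0$ for every complex bundle on every finite $3$-connected complex.

First take $K=\Sigma^2\mathbb{CP}^s$, and let $E$ be the Bott adjoint of $\mathcal O(1)-1$. Then $m_R(E)$ is adjoint to
$$\mathbb{CP}^s\to BU\xrightarrow{J}\mathrm{Pic}(R).$$
Its vanishing says that $\mathcal O(1)$ is $R$-orientable over $\mathbb{CP}^s$. The Thom space is $\mathbb{CP}^{s+1}$. So for every $s$ there is a class in $\tilde R^2(\mathbb{CP}^{s+1})$ restricting to $1$ on $\mathbb{CP}^1$.

The powers of such a class form bases of $R^*(\mathbb{CP}^{s+1})$ and of $R^*(\mathbb{CP}^s)$, so restriction between these groups is surjective. We can therefore choose the classes compatibly. By the Milnor sequence they come from a class on $\mathbb{CP}^\infty$, which is a complex orientation.

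Next take $K$ to be the $(j+4)$-skeleton of a finite type model of $BSU$. The space $B^2\mathrm{Pic}(R_j)$ is $(j+3)$-truncated, so $m_{R_j}$ is null on all of $BSU$. Looping twice shows that $BU\to\mathrm{Pic}(R_j)$ is null as an $E_2$-map. The universal property of Thom spectra [ACB] gives an $E_2$-ring map $MU\to R_j$. ∎

*Proof of Corollary C.* Take $K=S^{4s+2}$, where $s$ is a large multiple of $p-1$, and let $E$ generate $\pi_{4s+2}BU$. Then $m_{\mathbb S}(E)$ generates the image of the complex $J$-homomorphism in $\pi_{4s-1}\mathbb S$. This subgroup has index at most two in the image of the real $J$-homomorphism, whose order is divisible by $8$ and by $p$ [Ada]. So $m_{\mathbb S}(E)$ survives $p$-completion, and Theorem A applies. ∎

## 7. Proof of Theorem D

Put $N=k=n+1$. All smooth anticanonical divisors have deformation equivalent complements, so we may use the divisor of $w=x_1^N+\dots+x_N^N$. The manifold $X$ has the $\mu_N$-cover
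$$\pi:Y=\{x\in S^{2N-1}:w(x)>0\}\longrightarrow X .$$

### The skeleton

Use the Stein potential $\phi=\log(|x|^2/|w|^{2/N})$ on $X$. On $Y$, its Liouville form is a positive multiple of the standard contact form. So $Y$ is a Liouville hypersurface in $S^{2N-1}$. Put
$$\mathsf T=\{z\in\mathbb C:z^N\ge0\},\qquad\mathbb L=\mathsf T^N,\qquad\mathfrak f=\mathbb L\cap S^{2N-1}.$$
Thus $\mathsf T$ is a union of $N$ rays. The set $\mathfrak f$ is Pham's join of $N$ copies of $\mu_N$, which is homotopy equivalent to a wedge of $n$-spheres.

We check that $\mathfrak f$ is the skeleton of $Y$. The critical point equations are $\bar x_i=x_i^{N-1}/w$. Their solutions are the barycentres of the simplices of $\mathfrak f$.

At a barycentre, the Hessian is positive definite in the vanishing coordinates, and there are no cross terms. Write the other coordinates, up to symmetry and scale, as $1+u_i$ with $\sum u_i=0$. In these directions the Hessian is a positive multiple of
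$$\sum|u_i|^2-(N-1)\,\mathrm{Re}\sum u_i^2 .$$
So $\phi$ is Morse, and the negative space at a barycentre is the tangent space of its simplex.

Each simplex is invariant under the gradient flow, because the coordinate subspaces and their rotated real loci are fixed sets of isometries preserving $\phi$. Hence every stable manifold lies in $\mathfrak f$. Conversely, $\mathfrak f$ is compact and invariant, so it lies in the skeleton.

In particular $Y$ is $(n-1)$-connected. Its grading and background class are unique.

### The categories

Choose Floer data for the cocores of $X$ and pull them back to $Y$. The deck group then acts strictly, and freely on objects, on the category of lifted cocores. Chords and discs lift uniquely once one boundary label is lifted, so the quotient is the category of cocores of $X$. Cocores generate on both sides [CDGG, GPS1].

Put $\mathcal E=\mathrm{Perf}\,\mathcal W(X;\Lambda)^{op}$ and $\mathcal E'=\mathrm{Perf}\,\mathcal W(Y;\Lambda)^{op}$. Passing to opposite categories does not affect the existence of lifts. For a generator $\zeta$ of the deck group, we obtain a functor $\pi_*:\mathcal E'\to\mathcal E$ and natural equivalences
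$$\zeta^N\cong\mathrm{id},\qquad\pi_*\zeta\cong\pi_*,\qquad\hom(\pi_*A,\pi_*B)\simeq\bigoplus_{t\in\mathbb Z/N}\hom(A,\zeta^tB). \tag{4}$$

The hypersurface $Y$ inherits a stable polarisation from $\mathbb C^N$. We may therefore compute $\mathcal E'$ by microlocal sheaves, using the following known results.

1. There is an equivalence between $\mathcal E'$ and the compact objects of $\mu sh_{\mathfrak f}(\mathfrak f)=\mu sh_{\mathbb L}(\mathbb L\setminus0)$. It takes cocores to corepresentatives of microstalks [GPS2, Theorem 1.4].
2. The category $\mu sh_{\mathsf T}(\mathsf T)$, which is also the stalk at $0$, is $\mathrm{Ind}\,\mathcal C_\Lambda$. For a suitable choice $\zeta=e^{\pm2\pi i/N}$, the microstalk on the ray through $\zeta^u$ is corepresented by a shift of $C_{u,u+1}$. This is the standard description of the disc with $N$ stops [Nad, GPS2]. In particular, $C_{ab}$ has rank one microstalks on the rays $a$ and $b$, and zero microstalks on the others.
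3. External product identifies the sheaf of categories $\mu sh$ on a product of such skeleta with the external tensor product of the sheaves on the factors [KL, Theorem 1.4 and §3]; see also [LNS].

External product followed by restriction to $\mathbb L\setminus0$ defines a functor
$$F:\mathcal A_\Lambda\longrightarrow\mathcal E' .$$
Its values are compact: their stalks are compact, and $\mu sh_{\mathfrak f}(\mathfrak f)$ is a finite limit of stalk categories along colimit-preserving functors. Writing $\mathcal Hom$ for the sheaf of morphisms on $\mathsf T$, we have
$$\hom\big(F(\boxtimes A_i),F(\boxtimes B_i)\big)\simeq R\Gamma\big(\mathbb L\setminus0,\ \boxtimes_i\mathcal Hom(A_i,B_i)\big). \tag{5}$$
Let $\theta\in\hat\Gamma$ be the element over $(\zeta,\dots,\zeta)$ that acts as $\tau^{\otimes N}$. Put $g=\theta[-2]$. Since $\theta^N=[2N]$, we have $g^N=1$.

**Lemma 7.1.** *$\zeta F\cong Fg$.*

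*Proof.* For $a\le b$, the stalk of $\mathcal Hom(\tau^sP_a,\tau^sP_b)$ at $0$ is $\Lambda$, generated by the structure map. This map is invertible on every ray where both objects are nonzero. Indeed, for $a<b$ the only such ray is $s$, and the cone $C_{s+a,s+b}$ vanishes there. So the sheaf is constant of rank one on the intersection of the two supports.

By (5), for $\alpha\le\beta$ the complex $\hom(F\theta^sP_\alpha,F\theta^sP_\beta)$ is the cochain complex of a join of $N$ sets, each with one or two points. This join is contractible or an $n$-sphere. Hence $F$ and $F\theta$ are $n$-thin, and so is $\zeta F$.

The deck transformation permutes the cocores according to its action on the top simplices of $\mathfrak f$. So $\zeta FP_\alpha$ and $F\theta P_\alpha$ both have rank one microstalks on the top simplices of the sphere
$$\{\zeta,\zeta^{\alpha_1+1}\}*\dots*\{\zeta,\zeta^{\alpha_N+1}\}\subset\mathfrak f,$$
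and zero microstalks on the other top simplices. By involutivity of microsupport, both are supported on this sphere.

Microsheaves supported on two rays of $\mathsf T$ form a constant sheaf of categories with stalk $\mathrm{Mod}\,\Lambda$. By fact 3, microsheaves supported on our sphere are therefore local systems on $S^n$. Those of rank one are unique up to shift.

Lemma 2.2(b) now gives $\zeta F\cong F\theta[s]$ for some $s$. Iterating $N$ times gives $F\cong F[2N+Ns]$. Since $\mathrm{End}(F)$ is bounded and nonzero, $s=-2$. ∎

**Lemma 7.2.** *The functor $\pi_*F:\mathcal A_\Lambda\to\mathcal E$ is $(n-1)$-rigid.*

*Proof.* Its values are proper by (4), since cocores generate and the microstalks are perfect.

Define a constructible sheaf on $\mathsf T$ by the following limit over the twisted arrow poset:
$$\mathcal H_t=\lim_{a\le b}\mathcal Hom(P_a,\tau^tP_b).$$
By (4), (5) and Lemma 7.1,
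$$\mathrm{End}(\pi_*F)\simeq\bigoplus_{t=-1}^{N-2}R\Gamma\big(\mathbb L\setminus0,\ \mathcal H_t^{\boxtimes N}\big)[-2t].$$
The stalk of $\mathcal H_t$ at $0$ is $\lim_{a\le b}\hom(P_a,\tau^tP_b)$. Its stalk on a ray is the complex of natural transformations $\mathsf m\to\mathsf m\tau^t$, where $\mathsf m$ is the microstalk functor of that ray. By Yoneda, this is
$$\hom(C_{u,u+1},\tau^tC_{u,u+1})\simeq\hom(P_1,C_{t,t+1}).$$
There are three cases.

- **$t=0$.** All stalks are $\Lambda$, generated by the identity. So $\mathcal H_0$ is constant, and the summand is $C^*(\mathfrak f;\Lambda)$. The cofibre of the unit is $\ge n$.
- **$1\le t\le N-2$.** Here $\hom(P_1,C_{t,t+1})=0$. So $\mathcal H_t^{\boxtimes N}$ is supported at the origin, and the summand vanishes.
- **$t=-1$.** We have $\tau^{-1}P_b=C_{b-1,N-1}[-1]$. Each $\hom(P_a,\tau^{-1}P_b)$ is therefore zero or $\Lambda[-1]$, so all stalks of $\mathcal H_{-1}$ are $\ge1$. The stalks of $\mathcal H_{-1}^{\boxtimes N}$ are $\ge N$. The same bound holds for its sections, which are a limit of stalks over the face poset of $\mathfrak f$. After the shift, the summand is $\ge N-2=n-1$. ∎

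### Conclusion

Suppose $\mathcal E$ has an $R$-lift. Put $j=n-4$ and base change the lift to $R_j$. By Lemma 7.2, Proposition 3.2 applies to $\pi_*F$. By Lemma 7.1 and (4),
$$\pi_*Fg\cong\pi_*\zeta F\cong\pi_*F .$$
So $g$ is an element of order $N$ in $\mathrm{Stab}(\pi_*F)$. Proposition 3.2(b) gives maps
$$B\mu_N\longrightarrow B\,\mathrm{Stab}(\pi_*F)\simeq\mathfrak N(\pi_*F)\longrightarrow\mathfrak B_{R_j},$$
whose composite lifts the scalar inclusion $B\mu_N\to B\Gamma$. By (3), $m_{R_j}(\chi^{\oplus N})=0$.

We have $TX\oplus\mathbb C\cong\mathcal O(1)^{\oplus N}$, and $\mathcal O(1)|_X$ is the flat line bundle associated with $Y\to X$ and $\chi^{\pm1}$. The sign is immaterial, because $\chi\oplus\bar\chi$ is a complexification. Hence $m_{R_j}(TX)=0$. By (1), $m_R(TX)$ vanishes on the $(n-1)$-skeleton $X^{(n-1)}$. This proves the first assertion.

For the second, we use [AGLW, Theorem 1.3]: if $p$ is an odd prime and a Weinstein manifold with Maslov data over $\mathbb S$ has $c_1=\dots=c_{p-1}=0$ modulo $p$, then also $c_p=0$ modulo $p$. By passing to a subcritical thickening, this applies to any complex bundle on a finite complex.

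Let $N=pq$ as in the theorem, and put $x=c_1(\mathcal O(1))$. Modulo $p$,
$$c(TX)=(1+x)^{pq}=(1+x^p)^q .$$
So $c_1,\dots,c_{p-1}$ vanish and $c_p=qx^p$. The map $X\to B\mu_N$ is $n$-connected, and $q\ge3$ gives $2p\le n-1$. Therefore $qx^p\ne0$ in $H^{2p}(X^{(n-1)};\mathbb F_p)$. Thus $m_{\mathbb S}(TX)$ is nonzero on $X^{(n-1)}$, and $\mathcal W(X;\mathbb Z)$ has no $\mathbb S$-lift. ∎
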